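\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\pa}{\partial}
\newcommand{\ls}{\lesssim}
\newcommand{\eps}{\epsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\scri}{\mathscr I}
\newcommand{\sr}{\mathsf r}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{Price's law on spacetimes with several receding Kerr black holes}
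\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Price's law for the scalar wave equation on spacetimes with a smooth null infinity that settle down to any finite number of subextremal Kerr black holes with distinct velocities. Up to all horizons and up to null infinity, a solution with compactly supported data equals $\la b,x\ra/(t^2-|\vec x|^2)^2$ plus a remainder that decays almost one power faster. The four-vector $b$ is an explicit integral of the radiation field, and for generic data the rate $t^{-3}$ is attained at every black hole. No symmetry, smallness or a priori decay of the solution is assumed. The proof first bounds all vector fields of the solution by a single power of time, and then lowers that power by alternating the flat fundamental solution with local energy decay at each black hole.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

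The final state conjecture predicts that a generic asymptotically flat vacuum spacetime settles down to finitely many Kerr black holes that move apart. If there is one black hole, scalar waves are known to obey Price's law: they decay like $t^{-3}$, and generically no faster. In this paper we prove Price's law, with its leading term, for any number of black holes.

Let $\eta$ be the Minkowski metric, with signature $(-+++)$. For $x=(t,\vec x)$ in the cone $t>|\vec x|$ we write
\[
R=|\vec x|,\quad \omega=\vec x/R,\quad u=t-R,\quad \rho=1/R,\quad
\la x,x'\ra=tt'-\vec x\cdot\vec x',\quad s=\la x,x\ra .
\]
The inversion $X=x/s$ maps the cone to itself and satisfies $s^{-2}\eta=\eta_{\mu\nu}dX^\mu dX^\nu$. It sends timelike infinity to $X=0$, and future null infinity to $\scri=\{X^0=|\vec X|>0\}$. Near $\scri=\{\rho=0\}$, the functions $(u,\rho,\omega)$ are smooth coordinates.

\begin{definition}[Receding Kerr black holes]\label{def:kerr}
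Fix distinct future unit timelike vectors $v_1,\dots,v_N$ and parameters $|a_j|<M_j$. Let $(t_j,y_j)$ be linear inertial coordinates with $\pa_{t_j}=v_j$, and put $r_j=|y_j|$. Let $g_j$ be the Kerr metric with parameters $(M_j,a_j)$, written in coordinates $(t_j,y_j)$ that are regular across the future horizon and satisfy
\[
\pa_{t_j}g_j=0,\qquad dt_j\text{ is timelike},\qquad
|\pa^\alpha(g_j-\eta)|\ls_\alpha r_j^{-1-|\alpha|}.
\]
We denote the Boyer--Lindquist radius by $\sr_j$. We remove the tube $\{\sr_j<\sr_j^e\}$, where $\sr_j^e$ lies strictly between $M_j$ and the horizon radius. For a small $\delta>0$, the cones $\Gamma_j=\{r_j\le\delta t_j\}$ are disjoint.
\end{definition}

\begin{definition}[$N$-Kerr metrics]\label{def:metric}
A smooth Lorentzian metric $g$, defined for large $u$ outside the tubes, is an \emph{$N$-Kerr metric} if the following conditions hold.
\begin{enumerate}
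\item[(H1)] In $\Gamma_j$, $\ |\pa_{t_j}^k\pa_{y_j}^\alpha(g-g_j)|\ls_{k,\alpha}t_j^{-1-k}r_j^{-|\alpha|}$.
\item[(H2)] The metric $\hat g=s^{-2}g$ extends smoothly to $\scri$. Outside the cones $\Gamma_j$, its components in the coordinates $X$ satisfy
\[
|\pa_X^\alpha(\hat g_{\mu\nu}-\eta_{\mu\nu})|\ls_{\alpha,\eps}|X|^{1-\eps-|\alpha|}\qquad\text{for all }\eps>0.
\]
\item[(H3)] To leading orders, $g$ is in Bondi form. That is, in the coordinates $(u,\rho,\omega)$ the tensor $G=(dV_g/dV_\eta)R^2g^{-1}$ satisfies
\begin{gather*}
G^{u\rho}=1+O(\rho^3),\qquad G^{\rho\rho}=\rho^2-2\mathfrak m\rho^3+O(\rho^4),\qquad
G^{\rho A}=\rho^2U^A+O(\rho^3),\\
G^{AB}=\mathring g^{AB}-\rho\, C^{AB}+O(\rho^2),\qquad G^{uu},\,G^{uA}=O(\rho^2).
\end{gather*}
Here $\mathring g$ is the round metric, $\mathfrak m$ and $C$ depend on $(u,\omega)$, $C$ is trace free, and $U^A=-\frac12\mathring\nabla_BC^{AB}$.
\end{enumerate}
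The supermomentum aspect \cite{Mor} and the Bondi four-momentum of $g$ are
\[
\mathfrak M=\mathfrak m-\tfrac14\mathring\nabla_A\mathring\nabla_BC^{AB},\qquad
\mathbf p(u)=\frac1{4\pi}\int_{\mathbb S^2}\mathfrak M\,(1,\omega)\,d\omega .
\]
\end{definition}

In Section \ref{sec:notation} we construct a time function $\tau\approx u$ which equals $t_j$ in $\Gamma_j$ and whose level sets $\Sigma_\tau$ end on $\scri$. Fix a large $T_0$, and let $\cM$ be the part of $\{\tau\ge T_0\}$ outside the tubes. We study the Cauchy problem
\begin{equation}\label{eq:main}
\Box_g\phi=0\ \text{ in }\cM,\qquad\text{with smooth data on $\Sigma_{T_0}$ that vanish for large $R$.}
\end{equation}
The radiation field of $\phi$ is $\Psi_0=(R\phi)|_\scri$.

\begin{theorem}[Main theorem]\label{thm:main}
Let $g$ be an $N$-Kerr metric and let $\phi$ solve \eqref{eq:main}.
\begin{enumerate}
\item The integral
\begin{equation}\label{eq:b}
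b=-\frac2\pi\int_\scri\mathfrak M\,\Psi_0\,(1,\omega)\,du\,d\omega
\end{equation}
converges absolutely, and for every $\eps>0$,
\begin{equation}\label{eq:price}
\Big|\phi-\frac{\la b,x\ra}{(t^2-R^2)^2}\Big|\le\frac{C_{\phi,\eps}}{t\,u^{3-\eps}}\qquad\text{in }\cM.
\end{equation}
The same bound holds after applying to the difference any number of the vector fields $t_j\pa_{t_j}$, $r_j\pa_{y_j}$ in $\Gamma_j$, and of the scaling and Lorentz vector fields outside the cones. In particular, for bounded $r_j$, including the horizon,
\[
\phi=\la b,v_j\ra\,t_j^{-3}+O(t_j^{-4+\eps}),
\]
and on $\scri$ we have $\Psi_0=\frac14\la b,(1,\omega)\ra u^{-2}+O(u^{-3+\eps})$.
\item Suppose in addition that $\mathbf p(u)$ tends to a timelike vector as $u\to\infty$. Then $\la b,v_j\ra\ne0$ for every $j$, for all data outside a union of $N$ closed hyperplanes.
\end{enumerate}
\end{theorem}

\begin{remark}[Superposed Kerr metrics]\label{rem:example}
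Suppose each $g_j$ is in outgoing Kerr--Schild form for large $r_j$. We check in Section \ref{sec:example} that
\begin{equation}\label{eq:super}
g=\eta+\sum_j(g_j-\eta)
\end{equation}
is an $N$-Kerr metric, with $\mathfrak M=\sum_jM_j\la v_j,(1,\omega)\ra^{-3}$ and $\mathbf p=\sum_jM_jv_j$. So both parts of the theorem apply to it, for all masses, subextremal spins and distinct velocities.
\end{remark}

\begin{remark}We comment on the conclusions and the hypotheses.
\begin{itemize}
\item One four-vector governs the tails at all the black holes. Every linear relation among the $v_j$ is therefore inherited by the $N$ amplitudes.
\item The rate $t^{-1}$ in (H1) is the size of the field of one black hole at another. The loss $\eps$ in (H2) leaves room for the logarithmic drift of hyperbolic orbits. Indeed, straightening an orbit $v_jt_j+c_j\log t_j$ by a cut off translation changes the metric outside $\Gamma_j$ by $O(t^{-1}\log t)$.
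\item The early history of the spacetime plays no role. Section \ref{sec:upper} proves \eqref{eq:price}, for some $b$, whenever $R\phi$ is smooth up to $\scri$ and its Newman--Penrose constant vanishes.
\item The Einstein equations are not assumed, and \eqref{eq:super} does not solve them when $N\ge2$. We do not construct vacuum spacetimes with these asymptotics; see \cite{AK,SW} for that problem. Smoothness of $\scri$ is a real hypothesis, and the less regular expansions discussed in \cite{KK} are not treated here.
\end{itemize}
\end{remark}

\subsection{Local energy decay}
On Kerr, local energy decay was proved for small spin in \cite{TT}, among other works, and for all $|a|<M$ by Dafermos, Rodnianski and Shlapentokh-Rothman \cite{DRSR}. Estimates for metrics that converge to a single Kerr metric are in \cite{DHRT,MaS,Hin2}. For several moving potentials on Minkowski space, Chen \cite{Chen} proved energy, Strichartz and local energy estimates. Black holes are harder, because they perturb one another at top order while the estimate at each of them loses derivatives at the trapped set.

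\subsection{Pointwise decay and tails}
The rate $t^{-3}$ was predicted by Price \cite{Pri}. The upper bound was proved in \cite{DSS,Tat} for stationary metrics, and by Metcalfe, Tataru and Tohaneanu \cite{MTT} for nonstationary ones. Looi \cite{Looi} obtained such bounds from weak local energy decay alone. The leading term is due to Angelopoulos, Aretakis and Gajic \cite{AAG1,AAG2} and to Hintz \cite{Hin}. Luk and Oh \cite{LO} showed that on dynamical backgrounds, given weak decay of the solution, the tail is determined by the higher radiation fields.

In all of these works the strong field is confined to a neighbourhood of one worldline. For several receding \emph{extremal} black holes, Angelopoulos and Kadar \cite{AK} construct solutions backwards in time from a prescribed radiation field. We know of no earlier decay rate for the forward problem with $N\ge2$ receding black holes. For exact Kerr, \eqref{eq:price} has the same profile and remainder as \cite{Hin}.

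\subsection{The main ideas of the proof}
The hard step is an initial estimate. It is allowed to grow in time, but its exponent must not depend on the number of vector fields.

We commute with a vector field $W$ that equals $v_j$ near the $j$th black hole. It is chosen so that, along any flat light ray, the frequency measured by $W$ grows at most like $t^\eps$. Then $m$ derivatives grow at most like $t^{C_\eps+\eps m}$. The $W$-energy is indefinite in the ergoregions, but its negative part lives on rays that are redshifted at all times, so it is of lower order. Once derivatives are this cheap, the loss at the trapped sets is harmless and we can commute with scaling.

Pairing a top order estimate with a lossy one for the stationary metric follows \cite{HV,DHRT}. Our ergoregion argument uses the redshift effect \cite{DR} in the microlocal form of \cite{Vasy}. It reflects the fact that superradiant frequencies are not trapped \cite{DRSR}.

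We then run the iteration of \cite{MTT,Looi} around all the centres at once. The positive flat fundamental solution gains one power of the distance to the nearest black hole. Weak local energy decay converts this into one power of time. We take the first step in the inverted coordinates, as in the conformal method \cite{Chr}. There Huygens' principle shows that the only obstruction to further decay is a Taylor polynomial at $X=0$. As in \cite{AAG1,LO}, its coefficients can be read off at $\scri$. The constant term is the Newman--Penrose constant \cite{NP}, which vanishes, and the linear term is $b$.

\subsection{Summary of sections}
Section \ref{sec:notation} fixes notation. Sections \ref{sec:led} and \ref{sec:ergo} contain the estimates near one black hole. Sections \ref{sec:energy} and \ref{sec:initial} prove the initial estimate. Sections \ref{sec:gain} and \ref{sec:convert} carry out the two halves of the iteration. Parts (1) and (2) of Theorem \ref{thm:main} are proved in Sections \ref{sec:upper} and \ref{sec:lower}. Section \ref{sec:example} treats \eqref{eq:super}.

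\section{Notation and conventions}\label{sec:notation}

Functions are real valued. The notation $O(T^{\beta+})$ means $O(T^{\beta+\eps})$ for every $\eps>0$. We write $\pa^{\le k}w$ for the collection of derivatives of $w$ of order at most $k$. When we work near one black hole we drop the index $j$.

\subsection{The time function}
Conditions (H1) and (H2) persist when $\delta$ is decreased. Let $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$, and put
\[
\tau=\sqrt s\,F(\sqrt s/t)+\sum_j\chi\big(r_j/(\delta t_j)\big)(t_j-\sqrt s).
\]
Here $F(\sigma)=A_0\sigma$ near $\sigma=0$, $\ 0\le\sigma F'/F\le1$, and $F(\sqrt s/t)=1$ on the support of the sum. The logarithmic differential of the first term is a convex combination of the timelike covectors $d\log\sqrt s$ and $d\log(s/t)$. The sum changes $d\tau$ by $O(\delta)$.

Thus, for small $\delta$, $d\tau$ is timelike for $\eta$, and also for $g$ when $\tau$ is large. The function $\tau$ is homogeneous of degree one. It equals $t_j$ in $\Gamma_j$ and $A_0/X^0$ near $\scri$. We set $\cM_T=\cM\cap\{\tau\le T\}$, and we let $r=r_j$ in $\Gamma_j$ and $r=\tau$ elsewhere.

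\subsection{Coordinates and function classes}
Let $\Omega>0$ be smooth and homogeneous of degree zero, with $\Omega=1$ near the cones $\Gamma_j$ and $\Omega=\tau^2/s$ near $\scri$. We use the coordinates $z=\Omega x$, and $\pa$ means $\pa_z$. Near $\scri$ we have $z=\tau^2X$. So these coordinates are smooth up to and across $\scri=\{z^0=|\vec z|\}$, and $|z|\approx\tau$. From now on $\cM$ includes $\scri$, and \emph{smooth} means smooth up to the boundary. The scaling field is $S=x\cdot\pa_x=z\cdot\pa_z$.

Let $Z$ stand for $t_j\pa_{t_j}$ and $r_j\pa_{y_j}$ in $\Gamma_j$, and for $\tau\pa_z$ elsewhere.

\begin{definition}
A smooth function $w$ belongs to $\cA^\gamma$ if $Z^Jw=O(\tau^{-\gamma+})$ for all multi-indices $J$. It is \emph{tame} if for every $\eps>0$ there is $C_\eps$ such that $\pa^\alpha w=O(\tau^{C_\eps+\eps|\alpha|})$ for all $\alpha$.
\end{definition}

If $w$ is tame, so are $\pa w$ and $Sw$.

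\begin{lemma}[Interpolation]\label{lem:interp}\
\begin{enumerate}
\item Suppose $w$ is tame and $\|r^aw\|_{L^2(\cM_T)}=O(T^{\beta+})$, where $\beta\ge0$. Then the same bound holds for every $\pa^\alpha w$.
\item Suppose $w\in\cA^{\gamma'}$ for some $\gamma'$. If the root mean square of $w$ on each dyadic box $\{\tau\approx T,\ r\approx\varrho\}$ is $O(\varrho^{-a}T^{-\gamma+})$, then $w\in r^{-a}\cA^\gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use $\|w\|_{H^k}\ls\|w\|_{L^2}^{1-k/K}\|w\|_{H^K}^{k/K}$ and let $K\to\infty$. For (1), apply it on sets of unit size and sum by H\"older's inequality. The exponent obtained tends to $\beta+\eps k$, and $\eps$ is arbitrary. For (2), rescale the box to unit size. The $H^K$ norms are then $O(T^{-\gamma'+})$ for every $K$, and Sobolev embedding finishes the proof.
\end{proof}

\subsection{The conformal operator}
We put $\tilde g=\Omega^2g$, $\tilde\eta=\Omega^2\eta$, $\Phi=\phi/\Omega$, and
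\[
P\Phi=\Omega^{-3}\Box_g(\Omega\Phi)=(\Box_{\tilde g}+q)\Phi,\qquad P_0\Phi=\Omega^{-3}\Box_\eta(\Omega\Phi).
\]
In the cones, $P=\Box_g$. Near $\scri$, $P=\tau^{-6}(\Box_{\hat g}+\hat q)\tau^2$, where
\[
\hat q=s^3\Box_g(1/s)=\varsigma^{-2}\big(\varsigma\Box_{\hat g}\varsigma-2\hat g^{-1}(d\varsigma,d\varsigma)\big),\qquad\varsigma=\la X,X\ra.
\]
In the coordinates $(u,\rho,\omega)$, with covariant derivatives on the sphere, a direct calculation gives
\begin{equation}\label{eq:bondi}
\frac{dV_g}{dV_\eta}R^3\Box_g(\rho\Psi)=\pa_a(G^{ab}\pa_b\Psi)+\rho\,\pa_a(\rho^{-2}G^{a\rho})\Psi .
\end{equation}
By (H3) the right side has smooth coefficients, so $\hat q$ is smooth up to $\scri$. The bracket in the formula for $\hat q$ vanishes for the flat metric. Hence (H2) and Taylor's formula at $\varsigma=0$ give
\begin{equation}\label{eq:qhat}
|\pa_X^\alpha\hat q|\ls|X|^{-1-\eps-|\alpha|}.
\end{equation}
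It follows that $P_0$ is homogeneous of degree $-2$ with smooth coefficients, and
\begin{equation}\label{eq:P-P0}
P-P_0=\sum_{|\alpha|\le2}c_\alpha\pa^\alpha,\qquad c_\alpha\in r^{|\alpha|-3}\cA^0,\qquad c_0=0\text{ in the cones.}
\end{equation}

The inner boundaries $\sr_j=\sr_j^e$ are spacelike and $\scri$ is null. All of them are future boundaries, so no boundary conditions are needed. Extending the coefficients across them, we see that smooth data and smooth $P\Phi$ determine a unique smooth $\Phi$. On each $\cM_T$ it depends continuously on them.

\section{Local energy decay near each black hole}\label{sec:led}

Write $Dw=(\pa w,r^{-1}w)$. On a time slab, with $\varrho\ge1$ dyadic, let
\[
\|w\|_{LE^1}=\sup_\varrho\|r^{-1/2}Dw\|_{L^2(r\approx\varrho)},\qquad
\|F\|_{LE^*}=\sum_\varrho\|r^{1/2}F\|_{L^2(r\approx\varrho)}.
\]
On $\R^{1+3}$ we replace $r$ by $1+|y|$. We use two known decay estimates.

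\begin{theorem}[{\cite[Theorem 1.2 and the remarks after it]{Hin}}]\label{thm:kerr}
On a subextremal Kerr spacetime, for each $R_1$ there is $\ell$ with the following property. If $\Box_{g_j}w=0$ and the data at $t=0$ are smooth and supported in $r\le R_1$, then
\[
\sup_{r\le R_1}|\pa^{\le1}w(t)|\ls(1+t)^{-3}\|(w,\pa_tw)(0)\|_{H^\ell\times H^\ell},\qquad t\ge0.
\]
\end{theorem}

The statement in \cite{Hin} covers $\sr\ge M$. It uses a different stationary foliation, which is immaterial by finite time energy estimates. We need only that the rate is integrable.

\begin{theorem}[\cite{MT}; see also {\cite[Theorem 1.7]{MST}}]\label{thm:flat}
Let $g^\flat=\eta+(1-\chi(r/R_0))(g_j-\eta)$, with $R_0$ large. If $w$ is the forward solution of $\Box_{g^\flat}w=F$ on $\R^{1+3}$, then on every slab $\{t\le T\}$,
\[
\|\pa^{\le k}w\|_{LE^1}\ls_k\|\pa^{\le k}F\|_{L^1L^2+LE^*}.
\]
\end{theorem}

The cited result is the case $k=0$, and the others follow by commutation.

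\begin{lemma}[Weak local energy decay]\label{lem:led}
There is $\ell$ such that the forward solution of $\Box_{g_j}w=F_1+F_2$ satisfies, on every slab $\{t\le T\}$,
\[
\|w\|_{LE^1}\ls\|\pa^{\le\ell}F_1\|_{L^1L^2}+\|\pa^{\le\ell}F_2\|_{LE^*}.
\]
\end{lemma}

\begin{proof}
Let $F=F_1+F_2$ and $\chi^\flat=1-\chi(r/2R_0)$, so that $g^\flat=g_j$ on $\supp\chi^\flat$. Solve $\Box_{g^\flat}w^\flat=\chi^\flat F$ and put $w'=w-\chi^\flat w^\flat$. Then $\Box_{g_j}w'$ is supported in $r\le4R_0$. By Theorem \ref{thm:flat}, it is controlled in $L^1H^\ell+L^2H^\ell$. Duhamel's formula, Theorem \ref{thm:kerr} and Young's inequality then control $\|\pa^{\le1}w'\|_{L^2(r\le4R_0)}$. Finally apply Theorem \ref{thm:flat} to $\chi^\flat w'$.
\end{proof}

For a smooth $\Phi$ on $\cM$ we write $f=P\Phi$ and define
\[
\cN_m(T)=\|\pa^{\le m}\pa\Phi\|_{L^2(\Sigma_T)}+T^{-1}\|\Phi\|_{L^2(\Sigma_T)},\qquad
L(T)=\|\Phi\|_{H^1(\cK_T)}^2,
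\]
where $\cK_T=\cM_T\cap\bigcup_j\{\sr_j\le6M_j\}$. Fix $m_0=\ell+1$.

Suppose $\Phi$ vanishes near $\Sigma_{T_0}$, and let $\chi_j=\chi(2r_j/(\delta t_j))$. By (H1), the derivatives of $\Box_{g_j}(\chi_j\Phi)-\chi_jf$ of order at most $\ell$ are $O(\tau^{-1}\cN_{m_0}(\tau))$ in $L^2(\Sigma_\tau)$. So Lemma \ref{lem:led} gives
\begin{equation}\label{eq:LE}
L(T)^{1/2}+\sum_j\|\chi_j\Phi\|_{LE^1(\cM_T)}\ls\int_{T_0}^T\cN_{m_0}(\tau)\frac{d\tau}\tau+(\log T)^{1/2}\|r^{1/2}\pa^{\le\ell}f\|_{L^2(\cM_T)}.
\end{equation}

\section{Estimates in the ergoregions}\label{sec:ergo}

In this section and the next, gradients, divergences and volumes refer to $\tilde g$. Let $n=-\nabla\tau$, which is future timelike, and let
\[
Q_\xi=\xi\otimes\xi-\tfrac12\tilde g^{-1}(\xi,\xi)\,\tilde g,\qquad Q[w]=Q_{d w}.
\]
Fix one black hole, with horizon radius $\sr_+$, and fix $\sr^e<\sr_1<\sr_2<\sr_+$. We assume that $\Phi=0$ for $\tau\le T_1$, where $T_1$ is large.

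A cutoff $\vartheta\ge0$, depending on $T$, is \emph{admissible} if it is supported in $\{\sr_1\le\sr\le5M,\ t\le T+1\}$ and each positive power of it is bounded in $C^\infty$ uniformly in $T$. Pseudodifferential operators act on $\R^{1+3}$. Their symbols lie in bounded subsets of the uniform classes $S^k_{1,0}$, and their kernels are supported close to the diagonal. Constants are therefore independent of $T$ and $T_1$. Put
\[
\mathcal R_m(T)=\|f\|^2_{H^m(\cK_{T+2})}+L(T+2).
\]

\begin{lemma}[Rays of nonpositive energy]\label{lem:micro}
There is a time translation invariant operator $B$ of order zero with the following properties. It is elliptic at all Kerr null covectors over $\sr_1\le\sr\le5M$ for which $\xi(\pa_t)\xi(n)\le0$. For every $m\ge0$ and every admissible $\vartheta$,
\[
\|B(\vartheta\Phi)\|_{H^{m+1}}^2\ls\mathcal R_m(T).
\]
\end{lemma}

\begin{proof}
In ingoing Kerr coordinates write $\xi=-E\,dv+\zeta\,d\sr+\xi_\theta d\theta+\xi_\varphi d\varphi$, so that $E=-\xi(\pa_t)$. The Kerr symbol, multiplied by $\sr^2+a^2\cos^2\theta$, is
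\[
p_0=(\sr^2-2M\sr+a^2)\zeta^2-2\big((\sr^2+a^2)E-a\xi_\varphi\big)\zeta+\xi_\theta^2+\Big(\frac{\xi_\varphi}{\sin\theta}-aE\sin\theta\Big)^2.
\]
Its Hamilton vector field satisfies
\begin{equation}\label{eq:redshift}
H_{p_0}E=0,\qquad H_{p_0}\zeta=-2(\sr-M)\zeta^2+4\sr E\zeta .
\end{equation}
Since $-\pa_\sr$ is future null, $\zeta\ge0$ on future null covectors. Equality holds only for multiples of $(-\pa_\sr)^\flat$, and these have $E>0$. Therefore
\[
\mathcal B_c=\{p_0=0,\ \zeta>0,\ E\le c\zeta,\ \sr\le6M\}
\]
is compact modulo dilations and time translations. The covectors in the statement lie in $\pm\mathcal B_0$. Choose $c_0>0$ so small that $4\sr c_0\le\sr-M$ for $\sr\ge\sr^e$, and that $\mathcal B_{c_0}$ lies over $\sr<3M$. The latter is possible because $\pa_t$ is timelike for $\sr\ge3M$.

Let $p$ be the corresponding symbol for $g$. By (H1) and \eqref{eq:redshift}, $\mathcal B_{c_0}$ has a stationary conic neighbourhood $\mathcal U$ on which $\zeta\approx|\xi|$ and, for large $t$,
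\begin{gather*}
H_p\zeta\le-c\zeta^2,\qquad H_pt>0,\qquad H_p\sr<0\ \text{ if }\sr\le\sr_1,\\
H_p(E/\zeta)>0\ \text{ if }c_0/4\le E/\zeta\le c_0.
\end{gather*}
For $k\ge3/2$ consider, at large $|\xi|$, the symbol
\[
\mathsf a=\zeta^{k-1/2}\,\psi_1\,\psi_2(E/\zeta)\,\psi_3(\sr)\,\psi_4(t-T).
\]
The cutoffs are chosen as follows.
\begin{itemize}
\item $\psi_1$ is stationary, of degree zero, supported in $\mathcal U$, and equal to $1$ near $\mathcal B_{c_0}$.
\item $\psi_2$ decreases from $1$ to $0$ inside $(c_0/4,c_0/2)$.
\item $\psi_3$ increases from $0$ to $1$ inside $(\sr^e,\sr_1)$.
\item $\psi_4$ decreases from $1$ to $0$ inside $(1,2)$.
\end{itemize}
The factors $\psi_2,\psi_3,\psi_4$ are nonincreasing along $H_p$, and $|p|\gtrsim|\xi|^2$ on $\supp\psi_2\cap\supp d\psi_1$. Hence
\[
-H_p\mathsf a^2+C\zeta^{2k-4}p^2\tilde{\mathsf a}^2\ge c\,\zeta\mathsf a^2,
\]
where $\tilde{\mathsf a}$ is a product of four slightly larger cutoffs of the same kind.

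Let $A$ and $\tilde A$ be quantizations of $\mathsf a$ and $\tilde{\mathsf a}$. The operator $(\sr^2+a^2\cos^2\theta)\Box_g$ is formally self-adjoint for a smooth density. Pair its commutator with $A^*A$ against $\Phi$, and use the sharp G\aa rding inequality and Cauchy--Schwarz. This gives
\[
\|A\Phi\|_{H^{1/2}}\ls\|f\|_{H^{k-1}(\cK_{T+2})}+\|\tilde A\Phi\|_{H^{k-1/2}}+\|\Phi\|_{L^2(\cK_{T+2})}.
\]
Start with $k=m+1$ and repeat the estimate on the term $\tilde A\Phi$, lowering $k$ by $1/2$ each time, until that term is measured in $H^1$. The past component is treated in the same way. Finally, take $B$ elliptic on $\pm\mathcal B_0$ and microsupported in $\pm\{\psi_1\psi_2=1\}$, and use the microlocal elliptic estimate.
\end{proof}

\begin{lemma}[Coercivity of the commuted energy]\label{lem:garding}
Let $m\ge1$ and let $\vartheta$ be admissible. Let $\nu=n$, or let $\nu=\nabla\sr$ if $\vartheta$ is supported in $\sr\le\sr_2$. If $T_1$ is large, then
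\[
\int\vartheta^2Q[\pa_t^m\Phi](\pa_t,\nu)\ge c\int\vartheta^2|\pa^{\le m+1}\Phi|^2-C\mathcal R_m(T).
\]
\end{lemma}

\begin{proof}
In both cases $\nu$ is future timelike. On null covectors $Q_\xi(\pa_t,\nu)=\xi(\pa_t)\xi(\nu)$, and for Kerr this is positive wherever $B$ is not elliptic. By compactness, for a large constant $C$,
\[
\xi(\pa_t)^{2m}Q_\xi(\pa_t,\nu)+C|\xi|^{2m-2}p^2+C|\xi|^{2m+2}|\sigma(B)|^2\gtrsim|\xi|^{2m+2}.
\]
This holds first for Kerr, and then for $g$ at large times. G\aa rding's inequality for $w=\vartheta\Phi$ gives
\[
c\|w\|_{H^{m+1}}^2\le\int Q[\pa_t^mw](\pa_t,\nu)+C\big(\|\Box_gw\|_{H^{m-1}}^2+\|Bw\|_{H^{m+1}}^2+\|w\|_{L^2}^2\big).
\]
It remains to commute $\vartheta$ through the differential operators. Put
\[
d_k=\sum_{|\alpha|=k}\|\vartheta^{k/(m+1)}\pa^\alpha\Phi\|_{L^2(\supp\vartheta)}.
\]
Since $|\pa^\alpha\vartheta|\ls\vartheta^{1-|\alpha|/(m+1)}$, all the commutators are bounded in $L^2$ by $C\sum_{k\le m}d_k$. Integration by parts gives $d_k^2\ls d_{k-1}(d_k+d_{k+1})$. Hence $\sum_{k\le m}d_k\le\kappa d_{m+1}+C_\kappa d_0$ for every $\kappa>0$. Take $\kappa$ small and apply Lemma \ref{lem:micro}.
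\end{proof}

\section{Commuting with a vector field, and derivative estimates in $L^2$}\label{sec:energy}

The metric $\tilde\eta$ and the function $\tau$ extend to a slightly wider cone $|\vec z|\le(1+c_*)z^0$. The boundary of that cone is a spacelike future boundary. Given a vector field $W$, we put $\hat W=W+\dv W$ and $\hat\cL_W=\cL_W+\dv W$.

\begin{lemma}[A vector field with small blueshift]\label{lem:W}
Let $c_*$ be small. For each $\eps>0$ there are a future $\tilde\eta$-timelike vector field $W$ and a function $\Lambda$ on the wider cone with the following properties. The components of $W$ are homogeneous of degree $0$, and $\Lambda$ is homogeneous of degree $-1$. In a smaller cone $\Gamma_j'\subset\Gamma_j$ we have $W=\pa_{t_j}$ and $\Lambda=0$. With all quantities computed for $\tilde\eta$,
\begin{equation}\label{eq:W}
(\hat\cL_W\tilde\eta^{-1}-\Lambda\tilde\eta^{-1})(\xi,\xi)<\eps\,\tau^{-1}Q_\xi(W,n)\qquad\text{for all }\xi\ne0.
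\end{equation}
\end{lemma}

\begin{proof}
Along a future null bicharacteristic, put $E_Y=-\xi(Y)$, and let a dot denote $d/d\log\tau$. The Hamilton field of $\frac12\tilde\eta^{-1}(\xi,\xi)$ maps $E_W$ to $\frac12(\cL_W\tilde\eta^{-1})(\xi,\xi)$ and $\tau$ to $-\xi(n)$. So on null covectors \eqref{eq:W} says that
\begin{equation}\label{eq:blue}
\dot E_W<\tfrac\eps2E_W.
\end{equation}

In $\Gamma_j$ put $\mathbf y=y/t$ and $W=\pa_t+h(|\mathbf y|)\,\mathbf y\cdot\pa_y$. Here $h=0$ near $0$, $h=1$ near $\delta$, and $0\le\sigma h'(\sigma)\le\eps/10$. Such an $h$ exists because $\int_0d\sigma/\sigma=\infty$. For a ray with velocity $(1,\mathbf e)$ we have $E_W=1-h\,\mathbf y\cdot\mathbf e\ge1/2$ and $\dot{\mathbf y}=\mathbf e-\mathbf y$. Hence
\[
\dot E_W=-h(1-\mathbf y\cdot\mathbf e)-(\mathbf y\cdot\mathbf e)\,\nabla h\cdot(\mathbf e-\mathbf y)\le\eps/5.
\]

Outside the cones put $W=V/\tau$, where $V=S+c_1h_\infty\tau^{-1}K$ and $K=-\pa_{X^0}$. The function $h_\infty$ is a cutoff of degree zero, equal to $1$ near and beyond $\scri$ and to $0$ near the cones. The two definitions of $W$ match. Both $S$ and $K$ are conformal Killing, so $E_S$ and $E_K$ are constant, and
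\[
\dot E_V=c_1(\dot h_\infty-h_\infty)\tau^{-1}E_K.
\]
On $\supp dh_\infty$ the field $S$ is timelike, so $\tau^{-1}E_K\ls E_S$ there. Choose $c_1$ small, and then $c_*$ so small that $V$ is timelike on the wider cone. Then $\dot E_V\le E_V$, that is, $\dot E_W\le0$. This proves \eqref{eq:blue}.

Finsler's lemma states that a quadratic form which is positive on the nonzero null vectors of a second form becomes positive definite after adding a multiple of that form. So a value of $\Lambda$ exists at each point. The admissible values form an open interval, and it contains $0$ where $W=\pa_{t_j}$. A partition of unity on $\{\tau=1\}$ completes the proof.
\end{proof}

We measure $f=P\Phi$ by
\[
I_m(T)=\int_{\cM_T}r|\pa^{\le m}f|^2+\sum_j\int_{\cM_T\cap\Gamma_j}\min\big(|\pa^{\le m}f|\,|\pa^{\le m}\pa\Phi|,\ \tau^2|\pa^{\le m}f|^2\big).
\]

\begin{lemma}[Energy inequality]\label{lem:energy}
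For each $\eps>0$ there is $C_\eps$ with the following property. Let $m\ge1$, and suppose $\Phi=0$ for $\tau\le T_1$, where $T_1$ is large depending on $\eps$ and $m$. Then there is a continuous function $\cE\ge0$, vanishing for $T\le T_1-1$, such that
\begin{align}
\cE(T)&\le(C_\eps+\eps m)\int_{T_0}^T\cE(T')\frac{dT'}{T'}+C\,(I_m+L)(T+2),\label{eq:E1}\\
\cN_m(T)^2&\le C\big(\cE(T-C_0)+I_m(T)\big).\label{eq:E2}
\end{align}
Here $C_0\ge2$ is fixed, and $C$ depends on $\eps$ and $m$ but not on $T_1$ or $\Phi$.
\end{lemma}

\begin{proof}
Extend $\tilde g-\tilde\eta$, $q$ and $f$ to the wider cone by Seeley's extension operator, applied in the variable $|\vec z|/z^0$ along the level sets of $\tau$. This preserves the symbol bounds and the $L^2$ bounds in $I_m$. Extend $\Phi$ as the forward solution.

\emph{Step 1: the commuted equation.} Let $\Phi_i=W^i\Phi$ and $G_k=\hat\cL_W^k\tilde g^{-1}$. We have $G_k=O(\tau^{-k})$. By (H1), $G_k=O(\tau^{-k-1})$ in $\Gamma_j'$ for $k\ge1$. For large $\tau$, the field $W$ is uniformly timelike where all $\sr_j\ge3M_j$, and \eqref{eq:W} holds there for $\tilde g$.

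For every vector field $Y$ we have $\hat W\dv Y=\dv\hat\cL_WY$. Consequently
\[
\dv(\nabla\Phi_i+Y_i)=F_i,\qquad Y_i=\sum_{k=1}^i\binom ikG_k\,d\Phi_{i-k},\qquad F_i=\hat W^i(f-q\Phi).
\]
Put $e=\sum_{i\le m}|\pa\Phi_i|^2+\tau^{-2}\Phi^2$. For $1\le i\le m$ we have $|\Phi_i|\ls e^{1/2}$, and
\[
\hat\cL_WY_i=iG_1d\Phi_i+O(\tau^{-2}e^{1/2}),\qquad F_i=\hat W^if+O(\tau^{-2}e^{1/2}).
\]

\emph{Step 2: the currents.} For $1\le i\le m$ define
\[
J_i=Q[\Phi_i](W,\cdot)^\sharp+(W\Phi_i)Y_i-(Y_i\Phi_i)W+(i+\tfrac12)\Lambda\Phi_i(\nabla\Phi_i+Y_i).
\]
We use the identities
\begin{align*}
\dv Q[w](W,\cdot)^\sharp&=\Box_{\tilde g}w\,Ww-\tfrac12G_1(dw,dw),\\
\dv\big((Ww)Y-(Yw)W\big)&=(\dv Y)Ww-(\hat\cL_WY)w.
\end{align*}
They give
\begin{equation}\label{eq:divJ}
-\dv J_i=(i+\tfrac12)(G_1-\Lambda\tilde g^{-1})(d\Phi_i,d\Phi_i)+O(\tau^{-2}e)+O\Big(|\pa^{\le m}f|\sum_{k\le m}|\pa\Phi_k|\Big).
\end{equation}
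For $i=0$ put $J_0=Q[\Phi](W,\cdot)^\sharp-\tau^{-2}\Phi^2W$. Then
\[
|\dv J_0|\le|fW\Phi|+C_\eps\tau^{-1}(|\pa\Phi|^2+\tau^{-2}\Phi^2).
\]
Let $J=\sum_{i\le m}J_i$. Its density is
\[
\tilde e=-d\tau(J)=\sum_{i\le m}Q[\Phi_i](W,n)+\tau^{-2}\Phi^2\,W\tau+O(\tau^{-1}e).
\]
For large $\tau$ we have $\tilde e\approx e$ where all $\sr_j\ge3M_j$. For the same reason the flux through the outer boundary is nonnegative.

Let $\chi_2$ be a function of $\sr_j$ near each black hole. It equals $1$ exactly for $\sr_j\le3M_j$, is positive exactly for $\sr_j<5M_j$, and takes values in $[0,1]$. On $\supp\chi_2$ the first term on the right of \eqref{eq:divJ} is $O(\tau^{-2}e)$. Elsewhere we bound it by \eqref{eq:W}.

Outside the cones, the terms containing $f$ are at most $\tau^{-1}\tilde e+C\tau|\pa^{\le m}f|^2$. Inside them we use $\alpha\beta\le\min(\alpha\beta,\tau^2\alpha^2)+\tau^{-2}\beta^2$. Altogether,
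\begin{equation}\label{eq:bulk}
-\dv J\le(C_\eps+\eps m)\tau^{-1}(1-\chi_2^2)\tilde e+C\tau^{-2}e+C\cdot(\text{the integrands of $I_m$ and $L$}).
\end{equation}

\emph{Step 3: integration.} Let $\chi_1$ increase from $0$ to $1$ on $[\sr_1,\sr_2]$ in each black hole, and equal $1$ further out. Let $\Theta$ decrease from $1$ to $0$ on $[0,1]$. We take both to be normalized primitives of rescalings of $e^{-1/(\sigma(1-\sigma))}$. Then all positive powers of $\chi_1,\chi_1',\Theta,-\Theta'$ are smooth, and we arrange the same for $\chi_2$. Write $\Theta_T=\Theta(\tau-T)$. The divergence theorem gives
\[
\int|\Theta_T'|(1-\chi_2^2)\tilde e+\int|\Theta_T'|\chi_1\chi_2^2\,\tilde e+\int\Theta_T\chi_1'\,d\sr(J)\le-\int\Theta_T\chi_1\dv J.
\]
In the second and third integrals $W=\pa_t$, and $d\sr(J)=\sum_iQ[\Phi_i](\pa_t,\nabla\sr)+O(\tau^{-1}e)$. Apply Lemma \ref{lem:garding} to them for $i=1,\dots,m$. The terms with $i=0$ are bounded by $L(T+2)$, and the terms $O(\tau^{-1}e)$ are absorbed. So the left side is at least $\cE(T)-C(I_m+L)(T+2)$, where
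\[
\cE(T)=\int|\Theta_T'|\Big((1-\chi_2^2)\tilde e+c\,\chi_1\chi_2^2|\pa^{\le m+1}\Phi|^2\Big).
\]
On the right side use \eqref{eq:bulk} and $\Theta_T=\int_{-\infty}^T|\Theta_{T'}'|\,dT'$. The term $C\tau^{-2}e$ contributes at most $C\int^T\cE(T')T'^{-2}dT'$. For large $T_1$ this only adds $1$ to $C_\eps$. We obtain \eqref{eq:E1}.

\emph{Step 4: the remaining derivatives.} Where $W$ is timelike, the symbols of $P$ and $W^{m+1}$ have no common zero. Apply interior elliptic estimates on balls of a fixed size to $\Phi$ minus its mean, and use Poincar\'e's inequality. Together with the second term of $\cE$, this shows that $\cE(T)+I_m(T+1)$ controls
\[
\int|\pa^{\le m}\pa\Phi|^2+\tau^{-2}\Phi^2
\]
over $\cM\cap\{T+\frac13\le\tau\le T+\frac23\}$, outside the shells $\sr<\sr_2$. So it controls the same integral over one time slice of that set. In the shells $\sr$ is a time function, and past directed causal curves leave them in bounded time. The standard energy estimate on a time interval of bounded length now gives \eqref{eq:E2}.
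\end{proof}

\begin{proposition}\label{prop:tame}
There is $\beta_0>0$ such that the following hold for all smooth $\Phi$.
\begin{enumerate}
\item If $\beta\ge\beta_0$ and $I_{m_0}(T)=O(T^{2\beta+})$, then $\|r^{-1/2}D\Phi\|_{L^2(\cM_T)}=O(T^{\beta+})$.
\item If $P\Phi\in\cA^\gamma$ for some $\gamma$, then $\Phi$ is tame.
\end{enumerate}
\end{proposition}

\begin{proof}
Multiplying $\Phi$ by a cutoff in $\tau$ changes neither the hypotheses nor the conclusions. So we may take $T_1$ as large as we like.

(1) Use Lemma \ref{lem:energy} with $\eps=1$ and $m=m_0$. Let $\beta'>\beta$ and $T_1\ge\beta'+1$, and put $A(T)=\sup_{T'\le T}T'^{-2\beta'}\cE(T')$. By \eqref{eq:E2} and \eqref{eq:LE},
\[
L(T+2)\le\big(C\beta'^{-2}A(T)+C_{\Phi,\beta'}\big)T^{2\beta'},
\]
with $C$ independent of $\beta'$. Then \eqref{eq:E1} gives $A(T)\le C(\beta'^{-1}+\beta'^{-2})A(T)+C_{\Phi,\beta'}$. If $\beta_0$ is large, $A$ is bounded, and so $\cN_{m_0}(T)=O(T^{\beta+})$. This gives the claim where $r\approx\tau$. Elsewhere it follows from \eqref{eq:LE}, summed over the $O(\log T)$ dyadic radii.

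(2) There is one $\beta\ge\beta_0$ such that $I_m(T)=O(T^{2\beta})$ for all $m$. By (1), $L(T)=O(T^{2\beta+})$. Gronwall's inequality in \eqref{eq:E1}, followed by \eqref{eq:E2}, gives $\cN_m(T)^2=O(T^{2\beta+1+C_\eps+\eps m})$. Sobolev embedding on sets of unit size finishes the proof.
\end{proof}

\section{Initial $L^\infty$ estimates}\label{sec:initial}

\begin{proposition}\label{prop:initial}
If $\Phi$ is smooth and $f=P\Phi\in\cA^\gamma$ for some $\gamma$, then $\Phi\in\cA^{\gamma'}$ for some $\gamma'$.
\end{proposition}

\begin{proof}
\emph{Step 1: scaling derivatives.} By Proposition \ref{prop:tame}, every $S^k\Phi$ is tame. Since $P_0S=(S+2)P_0$,
\begin{equation}\label{eq:Sk}
PS^k\Phi=(S+2)^kf+\sum_{i<k}P_{k,i}S^i\Phi,
\end{equation}
where the operators $P_{k,i}$ have the form \eqref{eq:P-P0}. Choose $\beta\ge\beta_0$ such that
\[
\|r^{1/2}\pa^\alpha S^kf\|_{L^2(\cM_T)}=O(T^\beta)\qquad\text{for all }\alpha,k.
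\]
We prove by induction on $k$ that
\begin{equation}\label{eq:Sclaim}
\|r^{-1/2}DS^k\Phi\|_{L^2(\cM_T)}=O(T^{\beta+}).
\end{equation}

By \eqref{eq:P-P0},
\[
|\pa^{\le m_0}P_{k,i}w|\ls\tau^\eps r^{-1}\big(|\pa^{\le m_0+1}\pa w|+r^{-1}|w|\big).
\]
The induction hypothesis and Lemma \ref{lem:interp}(1) therefore give
\[
\|r^{1/2}\pa^{\le m_0}PS^k\Phi\|_{L^2(\cM_T)}=O(T^{\beta+}).
\]
By tameness, \eqref{eq:Sclaim} holds with some $\beta'\ge\beta$ in place of $\beta$. By Lemma \ref{lem:interp}(1), the same bound holds for $r^{-1/2}\pa^{\le m_0}\pa S^k\Phi$. Cauchy--Schwarz now shows that $I_{m_0}$, computed for $S^k\Phi$, is $O(T^{\beta+\beta'+})$. So Proposition \ref{prop:tame}(1) replaces $\beta'$ by $(\beta+\beta')/2$. Repeating this proves \eqref{eq:Sclaim}.

Interpolation and Sobolev embedding then give
\begin{equation}\label{eq:Spt}
\pa^\alpha S^k\Phi=O(\tau^{\beta+2})\qquad\text{for all }\alpha,k.
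\end{equation}

\emph{Step 2: away from $\scri$.} Remove a small conic neighbourhood of $\scri$. Consider a point at which $r=\varrho$ and $\tau=T$ are large, and rescale the ball of radius $c\varrho$ around it to unit size. In the new coordinates $(\varrho/T)S$ is uniformly timelike, with coefficients bounded in $C^\infty$. Hence $\varrho^2P+C(\varrho/T)^2S^2$ is uniformly elliptic if $C$ is large. By \eqref{eq:Sk}, on nested rescaled balls,
\[
\|S^k\Phi\|_{H^{l+2}}\ls\|S^k\Phi\|_{L^2}+\|S^{k+2}\Phi\|_{H^l}+T^\eps\sum_{i<k}\|S^i\Phi\|_{H^{l+2}}+T^{2-\gamma+\eps}.
\]
Start from \eqref{eq:Spt} and use induction on $l$, and for each $l$ on $k$. We obtain
\[
r^{|\alpha|}\pa^\alpha S^k\Phi=O(\tau^{\beta_1+}),\qquad\beta_1=2+\max(\beta,-\gamma).
\]
For bounded $r$ this is already contained in \eqref{eq:Spt}. Since $t_j\pa_{t_j}=S-y_j\cdot\pa_{y_j}$, we have $Z^J\Phi=O(\tau^{\beta_1+})$ for all $J$ in this region.

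\emph{Step 3: near $\scri$.} Let $w$ be $\tau^2\Phi$ times a cutoff of degree zero to a conic neighbourhood of $\scri$. By Step 2, the function $F=(\Box_{\hat g}+\hat q)w$ satisfies $|\pa_X^\alpha F|\ls|X|^{-C_1-|\alpha|}$, with $C_1$ independent of $\alpha$. On the slice $\{X^0=\sigma,\ |\vec X|\le\sigma\}$, let $\mathsf E$ be the $\hat g$-energy for the multiplier $K$, and put
\[
y_k(\sigma)=\|w\|_{L^2}+\sum_{|\alpha|\le k}\sigma^{|\alpha|+1}\mathsf E[\pa_X^\alpha w]^{1/2}.
\]
Time runs towards $\sigma=0$, so the powers of $\sigma$ contribute with a favourable sign. So does the flux through $\scri$. By (H2) and \eqref{eq:qhat},
\[
-\sigma y_k'\le(C+C_k\sigma^{1/2})y_k+C_k\sigma^{-C_1}.
\]
The constant $C$ comes only from differentiating $\|w\|_{L^2}$, and it does not depend on $k$. Gronwall's inequality gives $y_k=O(\sigma^{-C_2})$, with $C_2$ independent of $k$. Sobolev embedding on the rescaled slices completes the proof.
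\end{proof}

\section{Gaining $r$ decay from the fundamental solution}\label{sec:gain}

For a polynomial $\Pi$, put $\Phi_\Pi=\Pi(X)/(s\Omega)$. The function $s\Omega$ is smooth, positive and homogeneous of degree two. So $\Phi_\Pi\in\cA^{k+2}$ if $\Pi$ is homogeneous of degree $k$. Writing $\Box_X$ for the flat wave operator in the coordinates $X$, we have
\begin{equation}\label{eq:inversion}
\Box_X(s\Omega\Phi)=(s\Omega)^3P_0\Phi .
\end{equation}

\begin{proposition}\label{prop:gain}
Let $\gamma$ be an integer, $\Phi\in\cA^\gamma$ and $P\Phi\in r^{-2}\cA^{\gamma+1}$. Then there is a homogeneous polynomial $\Pi$ of degree $\gamma-2$, equal to zero if $\gamma<2$, such that $\Box_X\Pi=0$ and
\[
\Phi-\Phi_\Pi\in r^{-1}\cA^\gamma.
\]
\end{proposition}

\begin{proof}
Let $\chi_0$ be the product of a cutoff in $\tau$ that vanishes near $\Sigma_{T_0}$ and of cutoffs in the $r_j$ that vanish near the tubes. Each factor equals $1$ beyond a fixed distance. Then $w=s\Omega\chi_0\Phi$ extends by zero to a smooth function on $\{|\vec X|\le X^0,\ X\ne0\}$. It vanishes for large $X^0$.

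By \eqref{eq:P-P0}, $P_0(\chi_0\Phi)\in r^{-3}\cA^\gamma$. Let $d(X)$ be the angular distance from $X$ to the nearest ray $\R_+v_j$, so that $d\approx r/\tau$. Put $k=\gamma-2$ and $\kappa=k+1-2\eps$, with $\eps$ small. Since $r^{-3}\ls r^{-3+\eps}$, \eqref{eq:inversion} shows that $F=\Box_Xw$ satisfies
\[
|F|\ls|X|^{\kappa-2}d^{-3+\eps},\qquad\text{and}\qquad|\pa_X^\alpha F|\ls|X|^{\kappa-2-|\alpha|}\ \text{ outside the cones }\Gamma_j.
\]
Write $F=\sum F_\lambda$, where $\lambda\ls1$ is dyadic and $F_\lambda$ is supported in $X^0\approx\lambda$. Kirchhoff's formula gives $w=\sum w_\lambda$, where
\begin{equation}\label{eq:kirch}
w_\lambda(X)=-\frac1{4\pi}\int_{\R^3}F_\lambda\big(X+(|\vec Y|,\vec Y)\big)\frac{d\vec Y}{|\vec Y|}.
\end{equation}
The argument of $F_\lambda$ stays in the closed cone, and $w_\lambda=0$ for $|X|\gg\lambda$. There are two other cases.

\begin{itemize}
\item (The case $|X|\approx\lambda$) Let $X_j$ be the spatial part of $X$ in the frame of $v_j$. Then $|F_\lambda|\ls\lambda^{\kappa+1-\eps}\sum_j|X_j|^{-3+\eps}$. The measure in \eqref{eq:kirch} is positive and Lorentz invariant, so we may estimate the $j$th term in its own frame. On $\R^3$ we have $|\cdot|^{-1}*|\cdot|^{-3+\eps}=C|\cdot|^{-1+\eps}$. Therefore
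\[
|w_\lambda|\ls\lambda^\kappa d^{-1+\eps}.
\]
\item (The case $|X|\ll\lambda$) The argument of $F_\lambda$ lies within distance $|X|$ of $\scri$, so it is outside every $\Gamma_j$. Differentiating under the integral, we see that $w_\lambda$ is smooth up to $X=0$, with
\[
|\pa_X^\alpha w_\lambda|\ls\lambda^{\kappa-|\alpha|}.
\]
\end{itemize}

Suppose $k\ge0$. Let $\Pi_\lambda$ be the Taylor polynomial of $w_\lambda$ at $0$ of degree $k$. It solves the flat wave equation, because $w_\lambda$ does near $0$. Since $k<\kappa<k+1$, the series $\Pi=\sum\Pi_\lambda$ converges, and
\[
|w-\Pi|\ls\sum_{\lambda\gg|X|}\lambda^{\kappa-k-1}|X|^{k+1}+\sum_{\lambda\ls|X|}\sum_{i\le k}\lambda^{\kappa-i}|X|^i+|X|^\kappa d^{-1}\ls|X|^\kappa d^{-1}.
\]
We know that $w=O(|X|^{k-\eps})$, so $\Pi$ has no terms of degree less than $k$. If $k<0$ then $\kappa<0$, and summing the bounds on $w_\lambda$ gives the same estimate with $\Pi=0$.

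Dividing by $s\Omega$, we get $|\Phi-\Phi_\Pi|\ls r^{-1}\tau^{-\gamma+2\eps}$ where $\chi_0=1$. Where $\chi_0\ne1$, $r$ is bounded and this estimate is trivial. Lemma \ref{lem:interp}(2) supplies the derivatives.
\end{proof}

\section{Converting $r$ decay to $\tau$ decay}\label{sec:convert}

The next step is the conversion introduced in \cite{MTT}. As in \cite[Section 8]{Looi}, we derive it from weak local energy decay alone.

\begin{proposition}\label{prop:convert}
In the setting of Proposition \ref{prop:gain}, $\ \Phi-\Phi_\Pi\in\cA^{\gamma+1}$.
\end{proposition}

\begin{proof}
Put $\Phi'=\Phi-\Phi_\Pi\in r^{-1}\cA^\gamma$. There is nothing to prove where $r\approx\tau$. In $\Gamma_j$ we have $\Box_\eta\Phi_\Pi=0$, so
\[
\Box_{g_j}\Phi'=P\Phi-(\Box_g-\Box_{g_j})\Phi-(\Box_{g_j}-\Box_\eta)\Phi_\Pi\in r^{-2}\cA^{\gamma+1}.
\]
For the second term we used (H1). For the third we used that $\pa^\alpha\Phi_\Pi\in\cA^{\gamma+|\alpha|}$, and that $\Box_{g_j}-\Box_\eta=O(r^{-1})\pa^2+O(r^{-2})\pa$ has no term of order zero.

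Let $w$ be $\Phi'$ times a cutoff to $\Gamma_j\cap\{t_j\approx T\}$ which varies on the scale $T$. Since $\Phi'\in r^{-1}\cA^\gamma$, the commutator obeys the same bound. Thus
\[
\pa^{\le\ell}\Box_{g_j}w=O(r^{-2}T^{-\gamma-1+}).
\]
Each of the $O(\log T)$ dyadic radii contributes $O(T^{-\gamma-1/2+})$ to the $LE^*$ norm. By Lemma \ref{lem:led},
\[
\varrho^{-3/2}\|w\|_{L^2(r\approx\varrho,\ t_j\approx T)}=O(T^{-\gamma-1/2+}).
\]
The box has volume about $\varrho^3T$, so the root mean square of $\Phi'$ on it is $O(T^{-\gamma-1+})$. Now apply Lemma \ref{lem:interp}(2).
\end{proof}

\section{The upper bound and the leading term}\label{sec:upper}

Let $\Phi$ be smooth, and expand $\phi=\Omega\Phi$ at $\scri$:
\[
R\phi=\Psi_0+\rho\Psi_1+\rho^2\Psi_2+O(\rho^3).
\]
Near $\scri$, the function $R\Omega$ is smooth and homogeneous of degree one, and $u^{-1}\pa_\rho$ is a smooth scale invariant vector field. Hence
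\begin{equation}\label{eq:Psik}
\Phi\in\cA^\gamma\quad\Longrightarrow\quad\Psi_k=O(u^{1+k-\gamma+}).
\end{equation}
In the same way, (H2) gives $\mathfrak M=O(u^{0+})$.

If $P\Phi$ vanishes on $\scri$, the terms of order $\rho^0$ in \eqref{eq:bondi} give
\[
2\pa_u\Psi_1+\mathring\Delta\Psi_0=0.
\]
So the Newman--Penrose constant $\int_{\mathbb S^2}\Psi_1\,d\omega$ does not depend on $u$.

\begin{proposition}\label{prop:upper}
Suppose that $\Phi$ is smooth, that $P\Phi\in r^{-2}\cA^3$ vanishes on $\scri$, and that the Newman--Penrose constant is zero. Then $\Phi\in\cA^3$.
\end{proposition}

\begin{proof}
By Proposition \ref{prop:initial}, $\Phi\in\cA^\gamma$ for some integer $\gamma\le2$. As long as $\gamma<2$, Proposition \ref{prop:convert} raises $\gamma$ by one. At $\gamma=2$ it gives a constant $\Pi$ with $\Phi-\Phi_\Pi\in\cA^3$. Now
\[
\frac Rs=\frac1{2u}-\frac\rho4+O(\rho^2),
\]
so \eqref{eq:Psik} shows that $\Psi_1\to-\Pi/4$ as $u\to\infty$. Therefore $\Pi=0$.
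\end{proof}

\begin{proof}[Proof of part (1) of Theorem \ref{thm:main}]
The solution vanishes near $\scri\cap\Sigma_{T_0}$, so Proposition \ref{prop:upper} applies. Proposition \ref{prop:convert} with $\gamma=3$ gives a vector $b$ such that $\Phi-\Phi_\Pi\in\cA^4$ for $\Pi=\la b,X\ra$. We have $\Omega\Phi_\Pi=\la b,x\ra/s^2$ and $\Omega\approx u/t$, so \eqref{eq:price} follows. So do the bounds on derivatives, because the scaling and Lorentz fields are smooth, scale invariant and tangent to $\scri$.

It remains to compute $b$. First,
\[
\frac{R\la b,x\ra}{s^2}=\frac{b^0-\vec b\cdot\omega+b^0u\rho}{4u^2(1+u\rho/2)^2},
\]
and the coefficient of $\rho^2$ here is $-(b^0+3\vec b\cdot\omega)/16$. By \eqref{eq:Psik},
\begin{equation}\label{eq:limit}
\lim_{u\to\infty}\int_{\mathbb S^2}\Psi_2\,(1,\omega)\,d\omega=-\frac\pi4\,b.
\end{equation}
Next, the terms of order $\rho^1$ in \eqref{eq:bondi} give
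\[
4\pa_u\Psi_2+(\mathring\Delta+2)\Psi_1+2U^A\mathring\nabla_A\Psi_0-\mathring\nabla_A(C^{AB}\mathring\nabla_B\Psi_0)+(\mathring\nabla_AU^A-2\mathfrak m)\Psi_0=0.
\]
Multiply by $Y\in\{1,\omega^1,\omega^2,\omega^3\}$ and integrate over the sphere. The term with $\Psi_1$ drops out, since $(\mathring\Delta+2)\omega^i=0$ and $\int\Psi_1\,d\omega=0$. The Hessian of $Y$ is a multiple of $\mathring g$, so $\mathring\nabla_B(C^{AB}\mathring\nabla_AY)=-2U^A\mathring\nabla_AY$. After integration by parts the terms containing $\mathring\nabla Y$ cancel, and we are left with
\[
4\frac d{du}\int Y\Psi_2\,d\omega=\int Y(2\mathfrak m+\mathring\nabla_AU^A)\Psi_0\,d\omega=2\int Y\,\mathfrak M\,\Psi_0\,d\omega .
\]
The right side is $O(u^{-2+})$. Integrate from the initial sphere, where $\Psi_2=0$, and use \eqref{eq:limit}. This gives \eqref{eq:b}.
\end{proof}

\section{The lower bound for generic data}\label{sec:lower}

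\begin{proof}[Proof of part (2) of Theorem \ref{thm:main}]
Formula \eqref{eq:b} defines a continuous linear map $\Phi\mapsto b[\Phi]$ on the Fr\'echet space $\cA^3$. By Proposition \ref{prop:upper} and the closed graph theorem, the following two maps into $\cA^3$ are also continuous:
\begin{itemize}
\item the map from smooth data, supported in a fixed bounded part of $\Sigma_{T_0}$, to the solution;
\item the map from $f\in r^{-2}\cA^3$, vanishing on $\scri$ and for $\tau\le T_0+1$, to the forward solution of $P\Phi=f$.
\end{itemize}
So each $\la b,v_j\ra$ is a continuous linear functional of the data. It suffices to find one solution for which $b$ is timelike, since then none of these functionals is zero.

Choose a radial $f_0\in C_c^\infty(\{t>R\})$, supported outside the cones $\Gamma_j$, with $\int f_0\,dx=1$. Let $\psi$ be the retarded solution of $\Box_\eta\psi=f_0$. Then $\psi/\Omega$ is smooth up to $\scri$, and by Huygens' principle it is supported in $\tau\approx1$. Its radiation field $\Psi(u)$ is radial, and $\int\Psi\,du=-1/(4\pi)$.

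For large $T$ put $\psi_T(x)=\psi(x/T)$ and $f_T=\Box_\eta\psi_T$. The radiation field of $\psi_T$ is $T\Psi(u/T)$. Hence
\begin{equation}\label{eq:bT}
T^{-2}b[\psi_T/\Omega]=-8\int\Psi(u)\,\mathbf p(Tu)\,du\longrightarrow\frac2\pi\lim_{u\to\infty}\mathbf p(u).
\end{equation}

The error $e_T=(P-P_0)(\psi_T/\Omega)$ is supported in $\tau\approx T$. It vanishes on $\scri$, because at $\rho=0$ the right side of \eqref{eq:bondi} is the same for $g$ and for $\eta$. By \eqref{eq:P-P0}, $Z^Je_T=O(r^{-2}T^{-1+})$. So every seminorm of $e_T$ in $r^{-2}\cA^3$ is $O(T^{2+})$.

Let $\Phi'$ be the forward solution of $P\Phi'=-e_T$. It is supported in $\tau\gtrsim T$, and by continuity its radiation field is $O(T^{2+}u^{-2+})$. Thus $b[\Phi']=O(T^{1+})$. The function $\psi_T+\Omega\Phi'$ is the retarded solution of $\Box_g\phi=f_T$. By \eqref{eq:bT}, its vector $b$ is timelike when $T$ is large.

Finally, subtract the advanced solution of $\Box_g\phi=f_T$. The causal past of $\supp f_T$ in $\cM$ is compact, and it meets neither $\scri$ nor the inner boundaries. So the advanced solution exists and vanishes near $\scri$. The difference solves \eqref{eq:main} and has the same radiation field, hence the same $b$.
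\end{proof}

\section{Superposed Kerr metrics}\label{sec:example}

We verify Remark \ref{rem:example}. Let $(t_{BL},\sr,\theta,\varphi_{BL})$ be Boyer--Lindquist coordinates, and let $\Delta=\sr^2-2M\sr+a^2$. Let $k(\sr)\in[-1,1]$ be smooth, with $k=1$ for $\sr\le3M$ and $k=-1$ for $\sr\ge4M$. Define
\begin{gather*}
dt=dt_{BL}+k\frac{2M\sr}\Delta d\sr,\qquad d\varphi=d\varphi_{BL}+k\frac{2M\sr a}{(\sr^2+a^2)\Delta}d\sr,\\
y=\big(\sqrt{\sr^2+a^2}\,\sin\theta\,e^{i\varphi},\ \sr\cos\theta\big).
\end{gather*}
These are ingoing Kerr--Schild coordinates near the horizon and outgoing ones for large $\sr$. Since $|k|\le1$, $dt$ is timelike, so Definition \ref{def:kerr} is satisfied.

For $i\ne j$, the tensor $g_i-\eta$ is a symbol of order $-1$ in $\Gamma_j$. This gives (H1) for \eqref{eq:super}. The same reasoning gives (H2) away from $\scri$.

For large $\sr$ we have $g_j-\eta=2H\,l\otimes l$, where
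\[
H=\frac{M\sr}{\sr^2+a^2\cos^2\theta},\qquad l=dt-\frac{\sr^2+a^2\cos^2\theta}{\sr^2+a^2}d\sr-a\sin^2\theta\,d\varphi .
\]
Use first the coordinates $(u,\rho,\omega)$ of the rest frame. There $H=M\rho+O(\rho^3)$, and $l-du$ is a smooth one-form in $(\rho,\omega)$. The rescaling $(u,\rho)\mapsto(Tu,\rho/T)$ preserves $\rho^2\eta$, and it makes $\rho^2(g_j-\eta)$ of size $O(T^{-1})$ in $C^\infty$. Lorentz transformations act linearly on $X$, so (H2) holds near $\scri$ too.

Now return to the fixed frame, and put $K_j=\la v_j,(1,\omega)\ra$. On $\scri$ we have $r_j/R=K_j$ and $t_j-r_j=u/K_j$. So all components of $\rho^2(g_j-\eta)$ are $O(\rho^3)$, and its $uu$ component is $2M_jK_j^{-3}\rho^3+O(\rho^4)$. Inverting $\rho^2g$ gives (H3), with $C=0$ and $\mathfrak m=\sum_jM_jK_j^{-3}$. Direct integration gives $\frac1{4\pi}\int K_j^{-3}(1,\omega)\,d\omega=v_j$. Hence $\mathbf p=\sum_jM_jv_j$, which is timelike.

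\begin{thebibliography}{99}

\bibitem{AAG1} Y. Angelopoulos, S. Aretakis and D. Gajic, \emph{Late-time asymptotics for the wave equation on spherically symmetric, stationary spacetimes}, Adv. Math. 323 (2018).

\bibitem{AAG2} Y. Angelopoulos, S. Aretakis and D. Gajic, \emph{Late-time tails and mode coupling of linear waves on Kerr spacetimes}, arXiv:2102.11884.

\bibitem{AK} Y. Angelopoulos and I. Kadar, \emph{Matching conditions for scattering solutions of scalar wave equations on extremal Reissner--Nordstr\"om spacetimes}, arXiv:2602.14712.

\bibitem{Chen} G. Chen, \emph{Strichartz estimates for wave equations with charge transfer Hamiltonian}, arXiv:1610.05226.

\bibitem{Chr} D. Christodoulou, \emph{Global solutions of nonlinear hyperbolic equations for small initial data}, Comm. Pure Appl. Math. 39 (1986).

\bibitem{DHRT} M. Dafermos, G. Holzegel, I. Rodnianski and M. Taylor, \emph{Quasilinear wave equations on Kerr black holes in the full subextremal range $|a|<M$}, arXiv:2410.03639; see also arXiv:2212.14093.

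\bibitem{DR} M. Dafermos and I. Rodnianski, \emph{The red-shift effect and radiation decay on black hole spacetimes}, Comm. Pure Appl. Math. 62 (2009).

\bibitem{DRSR} M. Dafermos, I. Rodnianski and Y. Shlapentokh-Rothman, \emph{Decay for solutions of the wave equation on Kerr exterior spacetimes III: the full subextremal case $|a|<M$}, Ann. of Math. 183 (2016).

\bibitem{DSS} R. Donninger, W. Schlag and A. Soffer, \emph{On pointwise decay of linear waves on a Schwarzschild black hole background}, Comm. Math. Phys. 309 (2012).

\bibitem{Hin} P. Hintz, \emph{A sharp version of Price's law for wave decay on asymptotically flat spacetimes}, Comm. Math. Phys. 389 (2022); arXiv:2004.01664.

\bibitem{Hin2} P. Hintz, \emph{(Non-)Linear waves on asymptotically flat spacetimes. II: trapping, bound states, nonlinear applications}, arXiv:2606.28008.

\bibitem{HV} P. Hintz and A. Vasy, \emph{Global analysis of quasilinear wave equations on asymptotically Kerr--de Sitter spaces}, Int. Math. Res. Not. (2016).

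\bibitem{KK} I. Kadar and L. Kehrberger, \emph{Scattering, polyhomogeneity and asymptotics for quasilinear wave equations from past to future null infinity}, arXiv:2501.09814.

\bibitem{Looi} S.-Z. Looi, \emph{Pointwise decay for the wave equation on nonstationary spacetimes}, arXiv preprint (2021).

\bibitem{LO} J. Luk and S.-J. Oh, \emph{Late time tail of waves on dynamic asymptotically flat spacetimes of odd space dimensions}, arXiv:2404.02220.

\bibitem{MaS} S. Ma and J. Szeftel, \emph{Energy-Morawetz estimates for the wave equation in perturbations of Kerr}, arXiv:2410.02341.

\bibitem{MST} J. Metcalfe, J. Sterbenz and D. Tataru, \emph{Local energy decay for scalar fields on time dependent non-trapping backgrounds}, arXiv:1703.08064.

\bibitem{MT} J. Metcalfe and D. Tataru, \emph{Global parametrices and dispersive estimates for variable coefficient wave equations}, Math. Ann. 353 (2012).

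\bibitem{MTT} J. Metcalfe, D. Tataru and M. Tohaneanu, \emph{Price's law on nonstationary space-times}, Adv. Math. 230 (2012).

\bibitem{Mor} O. Moreschi, \emph{Supercentre of mass system at future null infinity}, Class. Quantum Grav. 5 (1988).

\bibitem{NP} E. T. Newman and R. Penrose, \emph{New conservation laws for zero rest-mass fields in asymptotically flat space-time}, Proc. Roy. Soc. A 305 (1968).

\bibitem{Pri} R. H. Price, \emph{Nonspherical perturbations of relativistic gravitational collapse. I}, Phys. Rev. D 5 (1972).

\bibitem{SW} D. Shen and J. Wan, \emph{Cauchy data for formation of multiple black holes with prescribed ADM parameters}, arXiv:2601.01517.

\bibitem{Tat} D. Tataru, \emph{Local decay of waves on asymptotically flat stationary space-times}, Amer. J. Math. 135 (2013).

\bibitem{TT} D. Tataru and M. Tohaneanu, \emph{A local energy estimate on Kerr black hole backgrounds}, Int. Math. Res. Not. (2011).

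\bibitem{Vasy} A. Vasy, \emph{Microlocal analysis of asymptotically hyperbolic and Kerr--de Sitter spaces}, with an appendix by S. Dyatlov, Invent. Math. 194 (2013).

\end{thebibliography}

\end{document}
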